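\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\ob}{\mathcal O}
\newcommand{\A}{\mathcal A}
\newcommand{\Co}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\pr}{\mathbb P}

\begin{document}
\title{Two-forms of corank one extend to projective symplectic varieties in numerical dimension at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $Y$ be a non-uniruled projective manifold with a holomorphic two-form of constant corank one. We prove that if $c_1(Y)^3\neq0$, then $Y$ is a hypersurface in a projective symplectic variety and the form is the restriction of the symplectic form. The canonical bundle is not assumed to be big or semiample. If $c_1(Y)^2\neq 0$, there is at most one such variety up to birational equivalence. Both exponents are optimal.
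\end{abstract}

\section{Introduction}
We work over $\Co$ and begin with the two classes of varieties to be compared.

\begin{dfn}[\cite{Be}]
A normal projective variety $X$ is {\bf symplectic} if its smooth locus carries a symplectic form $\sigma_X$ which extends holomorphically to a resolution of $X$.
\end{dfn}

\begin{dfn}
A {\bf presymplectic manifold} is a projective manifold $Y$ of dimension $d=2n-1\geq3$ with a holomorphic two-form $\sigma$ such that $\sigma^{n-1}$ has no zeros. The line subbundle $F=\ker\sigma\subset T_Y$ is its {\bf characteristic foliation}. An {\bf extension} of $(Y,\sigma)$ is a symplectic variety $X$ containing $Y$ as a hypersurface in its smooth locus, with $\sigma_X|_Y=\sigma$.
\end{dfn}

Every smooth hypersurface in a symplectic manifold of dimension at least four is presymplectic. Its foliation was studied by Hwang and Viehweg \cite{HV}, Amerik and Campana \cite{AC} and Abugaliev \cite{Ab}. In these works the ambient manifold is given. We consider the converse question.

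\begin{prob}\label{prob}
Which presymplectic manifolds have an extension? When is it unique?
\end{prob}

For $n=1$ the form $\sigma$ is zero, and one gets the classical questions about curves on K3 surfaces. Wahl found an obstruction to existence and conjectured a converse, which was proved by Arbarello, Bruno and Sernesi.

\begin{thm}[\cite{Wa}, \cite{ABS}]
A smooth hyperplane section of a K3 surface has non-surjective Wahl map. Conversely, a Brill--Noether--Petri curve of genus at least $12$ with non-surjective Wahl map is a hyperplane section of a K3 surface or of a limit of K3 surfaces.
\end{thm}

The reconstruction of the surface from the curve is Mukai's program; see \cite{Mu} and \cite{Fe}. For real manifolds, Gotay \cite{Go} showed that a germ of the ambient symplectic manifold always exists. His construction needs a complement to $F$ in $T_Y$, and a holomorphic complement cannot exist if $c_1(Y)^2\neq0$. We do not know of a published conjectural answer to Problem \ref{prob} for $n\geq2$.

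Put $K=K_Y$. The form $\sigma^{n-1}$ trivializes $\det(T_Y/F)$, so $F\cong K^{-1}$. If $K$ is not nef, all leaves of $F$ are rational curves by \cite[Theorem~2]{KST}. This observation is due to Pereira; see \cite[Section~8]{Ab}. Thus $Y$ is non-uniruled exactly when $K$ is nef, and we assume this from now on. Let $\nu$ be the numerical dimension of $K$, that is, the largest $k$ with $c_1(Y)^k\neq0$ in rational cohomology. The answer depends on $\nu$.\\

\textbf{Case of $\nu\geq3$.} Here there is no obstruction. This is our main result.

\begin{thm}\label{main}
Every non-uniruled presymplectic manifold with $\nu\geq3$ has an extension $X$. One can choose $X$ terminal and $\Q$-factorial.
\end{thm}

The theorem covers the whole range $3\leq\nu\leq 2n-1$, and it does not use the abundance conjecture. An example in the intermediate range is the preimage of a general hypersurface under a Lagrangian fibration with $n\geq4$, for which $\nu=n-1$. Singularities of $X$ cannot be avoided (Remark \ref{sing}). The theorem has consequences whose statements involve $Y$ alone.

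\begin{cor}\label{gap}
Let $Y$ be as in Theorem \ref{main}. Then $h^{1,0}(Y)\leq2n$. If $h^{1,0}(Y)=0$ and $h^{2,0}(Y)=1$, then $\nu=n-1$ or $\nu=2n-1$.
\end{cor}

\textbf{Case of $\nu=2$.} Uniqueness still holds, but existence fails.

\begin{thm}\label{uniq}
Let $X$ and $X'$ be extensions of a non-uniruled presymplectic manifold with $\nu\geq2$. Then the identity of $Y$ extends to a birational map $X\dashrightarrow X'$ which preserves the symplectic forms and is an isomorphism near $Y$.
\end{thm}

\begin{prop}\label{sharp}
In every odd dimension $d\geq3$ there is a presymplectic manifold with $\nu=2$ which has no extension. There is also one with $\nu=1$ which has non-birational extensions.
\end{prop}

\textbf{Case of $\nu\leq1$.} This case contains the products of a curve with a symplectic manifold, and so it includes the classical questions above. We give no criterion for existence when $\nu\leq2$ or when $Y$ is uniruled.\\

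The article is organized as follows. Section \ref{prel} collects known results. In section \ref{formal} we build a formal symplectic neighbourhood of $Y$. In section \ref{null} we show that $K$ is not numerically trivial on any divisor; this is the step which replaces semiampleness. In section \ref{alg} we use it to algebraize the neighbourhood. The last two sections contain the proofs of the results stated above.

\section{Vanishing theorems and minimal models}\label{prel}
In this section $W$ is a projective manifold of dimension $e$, $H$ is an ample divisor and $P$ is a nef divisor. The numerical dimension $\nu(P)$ is the largest $k$ with $P^k\cdot H^{e-k}>0$.

\begin{thm}[Kawamata--Viehweg, see {\cite[Section~4.3]{La}}]\label{kv}
One has $H^i(W,\ob(-P))=0$ for $i<\nu(P)$.
\end{thm}

\begin{dfn}
A subvariety $V\subset W$ of positive dimension is {\bf null} for $P$ if $P\cdot V\cdot H^{\dim V-1}=0$.
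\end{dfn}

Every curve in $V$ is a component of a complete intersection curve of $V$. Hence $V$ is null if and only if $P|_V$ is numerically trivial. In particular, the notion does not depend on the ample divisors used.

The next lemma is the Hodge index theorem on a general complete intersection surface.

\begin{lem}\label{index}
Assume $\nu(P)\geq2$. If $E\neq0$ is an effective $\mathbb R$-divisor whose components are null for $P$, then $E^2\cdot H^{e-2}<0$.
\end{lem}

\begin{lem}\label{inj}
Assume $\nu(P)\geq3$. Then the cup product with $c_1(P)$ is injective on $H^2(W,\ob_W)$.
\end{lem}
\begin{proof}
Let $\tau\neq0$ be a holomorphic two-form and $T\subset W$ a smooth complete intersection threefold. By the Lefschetz theorem $\tau|_T\neq0$. The divisor $P|_T$ is big, so it is the sum of an ample and an effective $\Q$-divisor. Hence $\int_Tc_1(P)\wedge\tau\wedge\bar\tau>0$.
\end{proof}

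\begin{lem}\label{free}
Let $\eta$ be a holomorphic form on $W$ with values in a flat line bundle, and let $\ell$ be a general member of a covering family of rational curves. Then the tangent vectors of $\ell$ lie in the kernel of $\eta$.
\end{lem}
\begin{proof}
The pull-back of $T_W$ to the normalization $\pr^1$ of $\ell$ is nef, and the flat bundle becomes trivial there. So the contraction of $\eta$ with $T_{\pr^1}$ is a section of a sum of negative line bundles.
\end{proof}

\begin{thm}[{\cite[Corollary~1.4.2]{BCHM}, \cite{Ka2}}]\label{mmp}
Let $(W,\Delta)$ be a klt pair such that $\Delta$ and $K_W+\Delta$ are big. A $(K_W+\Delta)$-minimal model program with scaling of an ample divisor terminates. It contracts every prime divisor in the stable base locus of $K_W+\Delta$. At each step, every component of the exceptional locus of the extremal contraction is covered by contracted rational curves.
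\end{thm}

\section{The formal neighbourhood}\label{formal}
Let $(Y,\sigma)$ be presymplectic. The form $\sigma$ is closed, so $Y$ has local coordinates $x,z_1,\dots,z_{2n-2}$ with $\sigma=\sum dz_{2i-1}\wedge dz_{2i}$. On such a chart $U$ the {\bf model} is the sheaf $\ob_U[[p]]$ with the Poisson bracket of $dp\wedge dx+\sigma$. Thus $\{p,x\}=1$, and $p$ and $x$ commute with the $z_i$.

\begin{lem}\label{darboux}
Let $U$ be a hypersurface in a holomorphic symplectic manifold $(M,\Omega)$ with $\Omega|_U=\sigma$. Then locally $x$ and the $z_i$ extend to coordinates $p,x,z_i$ on $M$ such that $U=\{p=0\}$ and $\Omega=dp\wedge dx+\sigma$.
\end{lem}
\begin{proof}
Extend $x$ arbitrarily and define a vector field $v$ by $\iota_v\Omega=dx$. It is transverse to $U$ because $dx|_F\neq0$. Let $p$ be the time of its flow starting from $U$, and extend the $z_i$ as constants along the flow. The closed form $\Omega-dp\wedge dx$ is killed by $\iota_v$, so it is the pull-back of its restriction $\sigma$.
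\end{proof}

\begin{dfn}
A {\bf thickening} of an open set $U\subset Y$ is a sheaf of Poisson algebras $\A$ with a surjection $\A\to\ob_U$, which is locally isomorphic to a model. Isomorphisms of thickenings preserve the bracket and induce the identity of $\ob_U$.
\end{dfn}

By Lemma \ref{darboux} any two thickenings are locally isomorphic, and the completion of an extension along $Y$ is a thickening. Let $I$ be the kernel of $\A\to\ob_U$. The map $h\mapsto\{h,\cdot\}$ identifies $I/I^2$ with $F$. For $k\geq1$ let $G_k$ be the sheaf of automorphisms of $\A$ which are the identity modulo $I^k$. Thus $G_1$ is the sheaf of all automorphisms.

\begin{lem}\label{aut}
There is an isomorphism $G_k/G_{k+1}\cong F^{k+1}$ which is compatible with all isomorphisms of thickenings.
\end{lem}
\begin{proof}
For $g\in G_k$ the map $g-\mathrm{id}$ induces a derivation $\A\to I^k/I^{k+1}$. In a model write, modulo $I^{k+1}$,
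$$g(x)=x+ap^k,\qquad g(z_i)=z_i+b_ip^k,\qquad g(p)=p+cp^k,$$
with $a,b_i,c\in\ob_U$. Modulo $I^k$ we get
$$\{g(p),g(x)\}=1+kcp^{k-1},\qquad\{g(z_i),g(x)\}=kb_ip^{k-1}.$$
Hence $c=b_i=0$. The derivation is therefore $ap^k\partial_x$, a section of $F\otimes I^k/I^{k+1}=F^{k+1}$. This defines an intrinsic homomorphism $G_k\to F^{k+1}$ with kernel $G_{k+1}$. It is surjective: the derivation $\{ap^{k+1}/(k+1),\cdot\}$ maps $I^j$ to $I^{j+k}$, and its exponential has the required image.
\end{proof}

\begin{prop}\label{thick}
If $\nu\geq2$, any two thickenings of $Y$ are isomorphic. If $\nu\geq3$, a thickening of $Y$ exists, and every line bundle on $Y$ extends to it.
\end{prop}
\begin{proof}
For two thickenings of $U$, let $\mathrm{Isom}_k$ be the sheaf of isomorphisms between them modulo $G_k$. The sheaf $\mathrm{Isom}_1$ has a unique section, and $\mathrm{Isom}_{k+1}\to\mathrm{Isom}_k$ is a torsor under $F^{k+1}$. If $H^1(U,F^j)=0$ for all $j\geq2$, global sections lift at each step, and their limit is an isomorphism. Since $F=K^{-1}$, Theorem \ref{kv} gives the first statement.

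Now cover $Y$ by finitely many Stein charts $U_i$ with models $\A_i$. Suppose that the sections $g_{ij}\in\mathrm{Isom}_k(\A_j,\A_i)$ satisfy the cocycle condition; this is automatic for $k=1$. The sets $U_i\cap U_j$ are Stein, so the $g_{ij}$ lift to $\mathrm{Isom}_{k+1}$. By Lemma \ref{aut} the products $g_{ij}g_{jl}g_{li}$ of the lifts form a \v Cech $2$-cocycle with values in $F^{k+1}$. If $\nu\geq3$, then $H^2(Y,F^{k+1})=0$, so the lifts can be corrected to a cocycle. In the limit we get gluing data for the $\A_i$.

Finally, the obstruction to extending a line bundle from $\A/I^k$ to $\A/I^{k+1}$ lies in $H^2(Y,F^k)=0$.
\end{proof}

\section{Null divisors}\label{null}
The aim of this section is the following statement.

\begin{thm}\label{nonull}
Let $Y$ be a non-uniruled presymplectic manifold with $\nu\geq3$. Then no prime divisor of $Y$ is null for $K$.
\end{thm}

Assume that $D$ is a null prime divisor. We will find a family of rational curves $\ell$ covering $D$ and compute $D\cdot\ell$ in two ways. As in \cite[Sections~5 and~7]{Ab}, the starting point is that an $F$-invariant divisor is coisotropic, which is a condition on its cohomology class.

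\begin{lem}\label{square}
The divisor $D$ is $F$-invariant and $[D]^2\cup\sigma^{n-2}=0$.
\end{lem}
\begin{proof}
The natural map $F|_D\to\ob_D(D)$ is a section of $\ob_D(K+D)$. By Lemma \ref{index} we have $(K+D)\cdot D\cdot H^{d-2}<0$, so this section is zero. Thus $D$ is invariant.

Put $N=T_Y/F$. The local equations of $D$ can be chosen constant along the leaves, so $[D]\in H^1(Y,\Omega^1_Y)$ comes from a class $\delta\in H^1(Y,N^*)$. The bundle $N^*$ has rank $2n-2$ and $\sigma$ is a section of $\Lambda^2N^*$. Moreover, $K$ is numerically trivial on a resolution of $D$. Hence
\begin{equation}\label{two}
\sigma^{n-1}\cup[D]=0,\qquad c_1(K)\cup[D]=0.
\end{equation}

The form $\sigma$ identifies $N$ with $N^*$. Since $H^2(Y,F)=0$, the class $\delta$ lifts to some $\kappa\in H^1(Y,T_Y)$. Contraction with $\kappa$ is a derivation $\theta$ of the ring $\bigoplus H^q(Y,\Omega^p_Y)$, of bidegree $(-1,1)$. With a suitable choice of sign, $\theta(\sigma)=[D]$. We also have $\theta(c_1(K))=0$, because the canonical bundle extends to every first order deformation of $Y$.

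Apply $\theta$ to the second relation in (\ref{two}). We get $c_1(K)\cup\theta[D]=0$, so $\theta[D]=0$ by Lemma \ref{inj}. Now apply $\theta$ to the first relation. We get $(n-1)\,\sigma^{n-2}\cup[D]^2=0$.
\end{proof}

Let $\rho:\tilde D\to D$ be the canonical resolution, which is an isomorphism over the smooth locus and commutes with smooth morphisms \cite{Wl}. Locally $D$ is the product of a leaf and a hypersurface in a transversal. Hence $\rho^*F$ is a subbundle of $T_{\tilde D}$, and $\rho^{-1}(\mathrm{Sing}\,D)$ is invariant under it. We view the inclusion as a nowhere vanishing section $\xi$ of $T_{\tilde D}\otimes\rho^*K$. The bundle $\rho^*K$ is numerically trivial, hence unitary flat. Put $e=\dim\tilde D=2n-2$. We omit $\rho^*$ in front of forms and classes.

\begin{lem}\label{eta}
There is a non-zero holomorphic $(e-1)$-form $\eta=\beta\wedge\sigma^{n-2}$ on $\tilde D$ with values in $\rho^*F$ such that
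$$\int_{\tilde D}[D]\wedge\eta\wedge\bar\eta=0.$$
\end{lem}
\begin{proof}
Let $\omega$ be a K\"ahler form on $Y$, and let $\tilde N^*\subset\Omega^1_{\tilde D}$ be the annihilator of $\xi$. It has rank $e-1$. By Hodge theory with unitary coefficients, the class $[\iota_\xi\omega]\in H^1(\tilde D,\rho^*K)$ is represented by $\bar\beta$ for some closed form $\beta\in H^0(\tilde D,\Omega^1_{\tilde D}\otimes\rho^*F)$. If $\beta=0$, then $[\omega]$ comes from $H^1(\tilde D,\tilde N^*)$ and $[\omega]^e=0$. This is impossible, so $\beta\neq0$.

The function $\beta(\xi)$ is constant. Contracting the identity $\beta\wedge\omega^e=0$ with $\xi$ and integrating, we obtain
$$\beta(\xi)\int_{\tilde D}\omega^e=e\int_{\tilde D}\beta\wedge\bar\beta\wedge\omega^{e-1}\neq0.$$
So $\beta(\xi)\neq0$. The form $\sigma$ has rank $2n-4$ at a general point of $D$. Therefore $\iota_\xi\eta=\beta(\xi)\sigma^{n-2}\neq0$.

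Put $\omega'=\beta\wedge\bar\beta/\beta(\xi)$. Then $\iota_\xi\omega'=\bar\beta$, so $[\omega]-[\omega']$ comes from $H^1(\tilde D,\tilde N^*)$. So does $[D]$, and $\sigma$ is a section of $\Lambda^2\tilde N^*$. As $\Lambda^e\tilde N^*=0$, we get $([\omega]-[\omega'])\cup[D]\cup\sigma^{n-2}=0$. By Lemma \ref{square},
$$\int_{\tilde D}[D]\wedge\omega'\wedge(\sigma\wedge\bar\sigma)^{n-2}=\int_Y[D]^2\wedge\omega\wedge(\sigma\wedge\bar\sigma)^{n-2}=0.$$
\end{proof}

The next argument adapts the treatment of exceptional divisors of symplectic manifolds in \cite{Dr}.

\begin{lem}\label{neg}
There is an almost holomorphic fibration $\tilde D\dashrightarrow B$ whose general fibre $\ell$ is a smooth rational curve, tangent to the kernel of $\eta$, with $D\cdot\ell<0$.
\end{lem}
\begin{proof}
Let $H$ be a general very ample divisor. Choose rational numbers $0<\varepsilon'\ll\varepsilon\ll1$ and put $\Delta=\varepsilon D+\varepsilon'H$. The pair $(Y,\Delta)$ is klt and $(K+\Delta)\cdot D\cdot H^{d-2}<0$. So $D$ lies in the stable base locus of $K+\Delta$, and it is contracted by the program
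$$Y=Y_0\dashrightarrow Y_1\dashrightarrow\cdots$$
of Theorem \ref{mmp}. In particular $D$ is uniruled. At a general point of $\tilde D$ the kernel of $\eta$ is a line, and by Lemma \ref{free} every covering family of rational curves is tangent to it. Hence the maximal rationally connected fibration $\tilde D\dashrightarrow B$, which is almost holomorphic \cite[IV.5]{Ko}, has one-dimensional fibres $\ell$. They form the only covering family of rational curves on $D$.

\emph{Claim. A subvariety $\Sigma\subsetneq D$ which meets the general curve $\rho(\ell)$ is not uniruled.}

Indeed, $\rho^{-1}(\Sigma)$ has a component $\Sigma'$ of dimension $e-1$ which dominates $B$. It is generically transverse to the kernel of $\eta$, so $\eta|_{\Sigma'}\neq0$.

Suppose first that $\rho(\Sigma')\not\subset\mathrm{Sing}\,D$. Then $\Sigma'\to\Sigma$ is birational, and $\Sigma'$ is not uniruled by Lemma \ref{free}, applied to the top degree form $\eta$ on a resolution.

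Otherwise $\Sigma'$ is a component of $\rho^{-1}(\mathrm{Sing}\,D)$, so $\rho(\Sigma')$ is $F$-invariant. On it $\sigma^{n-2}\neq0$, and the kernel of $\sigma$ contains $F$. Hence $\rho(\Sigma')$ has dimension $2n-3$, it equals $\Sigma$, and the kernel of $\sigma|_\Sigma$ is generically $F$. If $\Sigma$ were uniruled, Lemma \ref{free} would give a rational leaf $C$ of $F$. Then $K\cdot C=-2$, whereas $K$ is nef. This proves the claim.

Let $U_i\subset Y$ be the open set on which the first $i$ steps are isomorphisms. We also view it as an open subset of $Y_i$, whose complement has codimension at least two. As $K+\varepsilon'H$ is ample, for each $y\in U_i\setminus D$ the divisor $K+\Delta$ is $\Q$-linearly equivalent to an effective divisor which avoids $y$. So the curves contracted on $Y_i$ meet $U_i$ only inside $D$. In particular, all steps before the contraction of $D$ are flips.

Suppose that the general $\rho(\ell)$ lies in $U_i$ and that the next step is a flip. The components of the flipping locus which meet $U_i$ give uniruled proper subvarieties of $D$. By the claim they miss the general $\rho(\ell)$, which therefore lies in $U_{i+1}$. By induction $\rho(\ell)\subset U_i$ at the step which contracts $D$. The contracted rational curves cover $D$, so the general one is $\rho(\ell)$. Hence $(K+\Delta)\cdot\ell<0$. Since $K$ and $H$ are nef, $D\cdot\ell<0$.
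\end{proof}

\begin{proof}[Proof of Theorem \ref{nonull}]
Over a dense open set $B_0\subset B$ the fibration is smooth and proper. The form $\eta\wedge\bar\eta$ is closed and is killed by vertical vectors. So, up to a non-zero constant, it is the pull-back of a non-zero semipositive volume form $\mu$ on $B_0$. By Fubini's theorem the integral in Lemma \ref{eta} is a non-zero multiple of $(D\cdot\ell)\int_{B_0}\mu$. This contradicts Lemma \ref{neg}.
\end{proof}

We will use the theorem through the following vanishing statement.

\begin{cor}\label{van}
Let $Y$ be as in Theorem \ref{nonull} and let $L$ be a line bundle on $Y$. Then $H^1(Y,L\otimes K^{-j})=0$ for $j\gg0$.
\end{cor}
\begin{proof}
Let $W\subset Y$ be a smooth complete intersection of dimension at least $3$ which has no null prime divisor. We first show that a very general member $W'$ of a very ample linear system on $W$ has none either.

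Take a smooth complete intersection threefold $T\subset W$. Write $K|_T$ as the sum of an ample $\Q$-divisor and an effective $\Q$-divisor $E$, and fix $t\in T\setminus E$. No null curve of $T$ passes through $t$. A subvariety of codimension two in $W$ through $t$ contains a curve of $T$ through $t$, so it is not null. The effective cycles of codimension two with null components are parametrized by countably many components of Chow varieties. Each of these families sweeps out a closed set which misses $t$. So all null subvarieties of codimension two lie in countably many prime divisors $D_i\subset W$. For very general $W'$ each $D_i\cap W'$ is irreducible of codimension two. A null prime divisor of $W'$ would be one of them, and then $D_i$ would be null.

Starting from Theorem \ref{nonull}, we cut $Y$ down to a surface $S$ without null curves. At each step we take $\ob_W(W')\otimes L^{-1}$ ample. By the Kodaira vanishing theorem $H^1(W,L\otimes K^{-j}(-W'))=0$ for $j\geq0$. Hence $H^1(Y,L\otimes K^{-j})$ injects into $H^1(S,L\otimes K^{-j})$. Since $(K|_S)^2>0$, the bundle $K|_S$ is ample by the Nakai criterion. So the last group vanishes for $j\gg0$.
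\end{proof}

\section{Algebraization}\label{alg}
Let $\A$ be a thickening of $Y$, and assume $\nu\geq1$. Denote by $Y^{(k)}$ the compact complex space $(Y,\A/I^k)$. A section of an invertible $\A$-module is a compatible system of sections over all $Y^{(k)}$.

\begin{lem}\label{emb}
If $\nu\geq3$, there are an invertible $\A$-module $\mathcal M$ and global sections $s_0,\dots,s_N$ of $\mathcal M$ which define a closed embedding of $Y^{(2)}$ into $\pr^N$.
\end{lem}
\begin{proof}
Let $H$ be very ample and put $L=K\otimes H^{d+2}$. For all $m\geq0$ the bundle $L\otimes K^m$ is very ample and $H^1(Y,L\otimes K^m)=0$, by Kodaira vanishing and Castelnuovo--Mumford regularity. By Proposition \ref{thick} it is the restriction of $\mathcal L(m)=\mathcal L\otimes I^{-m}$ for some invertible $\A$-module $\mathcal L$.

By Corollary \ref{van} there is $j_0>0$ such that $H^1(Y,L\otimes K^{-j})=0$ for $j\geq j_0$. Put $\mathcal Q_m=\mathcal L(m)/\mathcal L(-j_0)$. By the choice of $j_0$, every section of $\mathcal Q_m$ lifts step by step to a section of $\mathcal L(m)$. Consider the exact sequences
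$$0\to\mathcal Q_{m-1}\to\mathcal Q_m\to L\otimes K^m\to0.$$
The maps $H^1(\mathcal Q_{m-1})\to H^1(\mathcal Q_m)$ are surjections of finite-dimensional spaces for $m\geq0$. So they are bijective for $m\gg0$, and then $H^0(\mathcal L(m))\to H^0(Y,L\otimes K^m)$ is surjective.

Take $\mathcal M=\mathcal L(m)$ with $m$ large. Lifts of a basis of $H^0(Y,L\otimes K^m)$ embed $Y$. Lifts of a basis of $H^0(Y,L\otimes K^{m-1})$ generate $\mathcal L(m-1)=I\mathcal M$. Together they embed $Y^{(2)}$.
\end{proof}

The next lemma rests on the usual count of formal sections, as in \cite{Ha}.

\begin{lem}\label{closure}
Let $s_0,\dots,s_N$ be sections of an invertible $\A$-module $\mathcal M$ which embed $Y^{(2)}$. Let $X_0\subset\pr^N$ be defined by all homogeneous relations between them. Then $X_0$ is a variety of dimension $2n$. Its normalization $X_1$ contains $Y$ in its smooth locus, and the completion of $X_1$ along $Y$ is $(Y,\A)$, compatibly with the maps to $\pr^N$.
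\end{lem}
\begin{proof}
Put $M=\mathcal M|_Y$. The $I$-adic filtration gives
$$\dim H^0(\mathcal M^k)\leq\sum_{j\geq0}h^0(Y,M^k\otimes K^{-j}).$$
The terms with $j\,(K\cdot M^{d-1})>k\,M^d$ vanish, so $O(k)$ terms remain. Choose $a>0$ such that $M^a\otimes K$ has a non-zero section. Each remaining term is at most $h^0(Y,M^{k+aj})=O(k^d)$. Thus the sum is $O(k^{2n})$. The ring $\bigoplus_kH^0(\mathcal M^k)$ is a domain, so $X_0$ is a variety of dimension at most $2n$.

Let $U$ be a connected chart on which $\A$ is a model and $s_i$ has no zeros. The coordinate ring of the affine open set $\{s_i\neq0\}\subset X_0$ embeds into $\A(U)=\ob(U)[[p]]$. The domain $\ob(U)$ is completely integrally closed, and so is $\ob(U)[[p]]$ by \cite[V, \S1.4]{Bo}. Hence the embedding extends uniquely to the normalization. We get compatible morphisms $Y^{(k)}\to X_1$. They are closed embeddings, because their compositions with $X_1\to\pr^N$ are.

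At each point $y\in Y$ we thus have a surjection $\hat\ob_{X_1,y}\to\Co[[p,x,z_1,\dots,z_{2n-2}]]$. The source is a domain, since $X_1$ is normal, and its dimension is at most $2n$. So the surjection is an isomorphism, and the lemma follows.
\end{proof}

\section{The case of numerical dimension at least three}
\begin{proof}[Proof of Theorem \ref{main}]
Take the thickening given by Proposition \ref{thick}. Apply Lemmas \ref{emb} and \ref{closure}, and resolve the singularities of $X_1$ away from $Y$. We obtain a projective manifold $\tilde X\supset Y$ with $\ob_Y(Y)\cong K$. The bracket of the thickening gives a non-degenerate two-form $\hat\sigma$ on $T_{\tilde X}|_Y$ whose restriction to $T_Y$ is $\sigma$.

\emph{Step 1: extending the form.} The divisor $Y$ is nef on $\tilde X$, of numerical dimension $\nu+1\geq4$. By Theorem \ref{kv} and Hodge symmetry,
\begin{equation}\label{lef}
H^0(\tilde X,\Omega^i_{\tilde X})\cong H^0(Y,\Omega^i_Y)\qquad\text{for }i\leq2.
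\end{equation}
Let $\tilde\sigma$ be the two-form on $\tilde X$ which extends $\sigma$.

\emph{Step 2: non-degeneracy along $Y$.} By adjunction $K_{\tilde X}|_Y$ is trivial. So $\tilde\sigma^n$ vanishes either nowhere on $Y$ or everywhere on $Y$. Assume the latter. Then the kernel of $\tilde\sigma$ on $T_{\tilde X}|_Y$ is a subbundle $V$ of rank two with $V\cap T_Y=F$. The $\hat\sigma$-orthogonal of $F$ is $T_Y$, so $\hat\sigma$ is non-degenerate on $V$. Hence the $\hat\sigma$-orthogonal $V^\perp$ is a complement to $F$ in $T_Y$. The Lie bracket, followed by the projection to $F$, is a partial connection on $F$ along $V^\perp$. By Bott's argument $c_1(F)$ then comes from $H^1$ of the line bundle $(T_Y/V^\perp)^*\subset\Omega^1_Y$. So $c_1(F)^2=0$, a contradiction.

Thus the zero divisor $R$ of $\tilde\sigma^n$ is an effective canonical divisor disjoint from $Y$.

\emph{Step 3: contracting $R$.} Let $H$ be a general very ample divisor on $\tilde X$ and let $R_1$ be a component of $R$. The components of $R$ are null for $Y$. The $\mathbb R$-divisors $P$ with $R_1\leq P\leq R$ form a compact set. By Lemma \ref{index}, for small rational $\varepsilon>0$ all of them satisfy
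\begin{equation}\label{eps}
P\cdot(P+\varepsilon H)\cdot H^{2n-2}<0.
\end{equation}
Suppose that an effective divisor $G\sim_\Q R+\varepsilon H$ does not contain $R_1$. Subtract from $R$ and $G$ their common part. We get effective divisors $P$ and $G'$ without common components, such that $R_1\leq P\leq R$ and $P+\varepsilon H\equiv G'$. This contradicts (\ref{eps}). So for small $\varepsilon$ every component of $R$ lies in the stable base locus of $K_{\tilde X}+\varepsilon H$.

Run the $(K_{\tilde X}+\varepsilon H)$-program with scaling of $H$, and let $X$ be the result. At each step the transform of $H$ is positive on the extremal ray, so the canonical class is negative on it. Hence $X$ is terminal and $\Q$-factorial, and all contracted curves lie in the transforms of $R$. In particular nothing changes near $Y$. By Theorem \ref{mmp} all components of $R$ are contracted. So $\tilde\sigma$ induces a two-form on the smooth locus of $X$ whose $n$-th power has no zeros. Thus $X$ is an extension of $(Y,\sigma)$.
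\end{proof}

\begin{proof}[Proof of Corollary \ref{gap}]
The manifold $\tilde X$ has Kodaira dimension zero, so $h^{1,0}(\tilde X)\leq2n$ by \cite{Ka1}. Now use (\ref{lef}).

If $h^{1,0}(Y)=0$ and $h^{2,0}(Y)=1$, then $X$ is a primitive symplectic variety by (\ref{lef}). It satisfies the Fujiki relation $\alpha^{2n}=c\,q(\alpha)^n$, where $q$ is a quadratic form on $H^2(X,\mathbb R)$ and $c>0$ \cite{Sc}. For an ample $H$, the polynomial $(Y+tH)^{2n}=c\,q(Y+tH)^n$ therefore vanishes at $t=0$ to order $0$, $n$ or $2n$. This order equals $2n-(\nu+1)$.
\end{proof}

\section{Uniqueness and the case of small numerical dimension}
\begin{proof}[Proof of Theorem \ref{uniq}]
By Proposition \ref{thick} the completions of $X$ and $X'$ along $Y$ are isomorphic thickenings. So we can embed one thickening into $X\times X'\subset\pr^N$. Apply Lemma \ref{closure} and resolve the singularities. We get a projective manifold $\Gamma\supset Y$ with morphisms $f:\Gamma\to X$ and $f':\Gamma\to X'$. Both are \'etale along $Y$ and restrict to the identity on $Y$. Moreover $f^*\sigma_X=f'^*\sigma_{X'}$, since this holds in the completion.

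Write $f^*Y=Y+Y'$. The divisor $Y'$ is effective and disjoint from $Y$. It is nef, because $f^*Y$ is nef and agrees with $Y'$ near the support of $Y'$. The nef divisor $Y$ has numerical dimension at least $3$ on $\Gamma$, so $Y'=0$ by Lemma \ref{index}. Thus $f^{-1}(Y)=Y$. Hence $f$ has degree one and is an isomorphism over a neighbourhood of $Y$. The same holds for $f'$.
\end{proof}

\begin{rmk}\label{sing}
Let $A$ be an abelian variety of dimension $2n\geq4$ and Picard number one. Let $Y$ be a general hyperplane section of $X=A/\pm1$, with the restriction of a symplectic form. The variety $X$ is terminal and $\Q$-factorial of Picard number one. Birational minimal models are isomorphic in codimension one, so $X$ is its only minimal model. By Theorem \ref{uniq}, $(Y,\sigma)$ has no smooth extension.
\end{rmk}

\begin{proof}[Proof of Proposition \ref{sharp}]
Let $(S,\sigma_S)$ be a product of $n-2$ projective K3 surfaces, $E$ an elliptic curve and $C_1,C_2$ curves of genus $n$. On $C_i$ choose holomorphic one-forms $\alpha_i,\alpha_i'$ without common zeros. The form
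$$\tau=dz\wedge(\alpha_1+\alpha_2)+\alpha'_1\wedge\alpha'_2$$
has no zeros on $E\times C_1\times C_2$. So $Y=E\times C_1\times C_2\times S$ with the form $\tau+\sigma_S$ is presymplectic, and $\nu=2$.

Suppose that it has an extension, and let $\tilde X$ be a resolution of that extension which is an isomorphism near $Y$. The divisor $Y$ is nef of numerical dimension $3$ on $\tilde X$. By Theorem \ref{kv}, $h^1(\ob_{\tilde X})=h^1(\ob_Y)=2n+1$. But $\tilde X$ has Kodaira dimension zero, so this contradicts \cite{Ka1}.

For the second statement let $C$ be a smooth plane quartic and $Y=C\times S$ with the form $\sigma_S$. Then $\nu=1$, and $S'\times S$ is an extension for every smooth quartic surface $S'\supset C$. These surfaces vary in moduli, so the Hodge structure on $H^2(S'\times S,\mathbb Z)$ takes uncountably many isomorphism classes. It is a birational invariant of projective manifolds with trivial canonical bundle, so these extensions are not all birational.
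\end{proof}

\end{document}
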